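\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newcommand{\T}{\mathbf{T}}
\newcommand{\B}{\mathbf{B}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\W}{\mathbf{W}}
\newcommand{\LL}{\mathbf{L}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\Sph}{\mathbf{S}}
\newcommand{\gTMF}{\mathbf{TMF}}
\renewcommand{\O}{\mathcal{O}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\Ga}{\Gamma}
\newcommand{\gl}{\mathrm{gl}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\TMF}{\mathrm{TMF}}
\newcommand{\MUP}{\mathrm{MUP}}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\CAlg}{CAlg}
\DeclareMathOperator{\QCoh}{QCoh}
\DeclareMathOperator{\Glo}{Glo}
\DeclareMathOperator{\Orb}{Orb}
\DeclareMathOperator{\Fun}{Fun}
\DeclareMathOperator{\Map}{Map}
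\DeclareMathOperator{\map}{map}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\sh}{sh}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator*{\colim}{colim}

\numberwithin{equation}{section}
\newtheorem{theoremalph}{Theorem}
\renewcommand{\thetheoremalph}{\Alph{theoremalph}}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem*{introdef}{Definition}
\newtheorem{mydef}[equation]{Definition}
\newtheorem{recall}[equation]{Recollection}
\newtheorem{construction}[equation]{Construction}

\begin{document}
\title{Topological modular forms as a localisation\\ of the global sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that $\TMF$-modules embed fully faithfully into global spectra for the family of abelian compact Lie groups. The image is cut out by two conditions on circle fixed points, modelled on the theorems of Riemann--Roch and Abel in genus one. Neither condition mentions a multiplication, an orientation, or a formal group. The equivariant $\TMF$ of Lurie and Gepner--Meier is therefore a finite Bousfield localisation of the global sphere spectrum. As applications, every stable global operation on $\TMF$ is multiplication by a scalar, and the multiplication on global $\TMF$ is unique. At chromatic heights two and above, the Riemann--Roch condition alone suffices.
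\end{abstract}

\tableofcontents

\addcontentsline{toc}{section}{Introduction}
\section*{Introduction}

Integral equivariant elliptic cohomology is built from spectral algebraic geometry. Lurie \cite{ec3} starts from an oriented $\mathbf{P}$-divisible group and Gepner--Meier \cite{gm} from an oriented elliptic curve. Davies \cite{davies} compares the two theories by tracing both back to the same torsion points. He also points out that transfers make these theories more rigid, since not every morphism of group objects respects them. The transfers are recorded in the global ring spectra of Gepner--Linskens--Pol \cite{glp}, whose universal elliptic example we denote by $\gTMF$.

A comparison of this kind needs a geometric presentation of both sides. One would like to be able to recognise equivariant elliptic cohomology from its homotopy theory alone. We show that this is possible, and that the transfers are rigid enough to determine even the nonequivariant ring spectrum $\TMF$.

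\subsection*{The characterisation}

Let $\Sp_\gl$ be the category of global spectra for the family of abelian compact Lie groups \cite{schwede}. An object $X$ has a genuine $A$-spectrum $X_A$ for each such group $A$, with fixed points $X^A$. Write $\T$ for the circle and $z$ for its tautological character.

\begin{introdef}
A global spectrum $X$ is \emph{elliptic} if the following hold for all $A$.
\begin{itemize}
\item[(RR)] Inflation and the dimension-shifting transfer give an equivalence
\[X^A\oplus \Sigma X^A\xrightarrow{\ \simeq\ } X^{A\times\T}.\]
\item[(Ab)] If $V$ is a virtual complex $A$-representation of dimension zero whose determinant is nontrivial, then
\[\Phi^A\big((X_{A\times \T}\otimes S^{V\otimes z})^{\T}\big)=0.\]
\end{itemize}
\end{introdef}

For $\gTMF$, the first condition is the main computation of \cite{gm}. It expresses the Riemann--Roch theorem for the divisor $e$ on an elliptic curve. The second expresses Abel's theorem: a divisor of degree zero whose points have nonzero sum has no cohomology.

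\begin{theoremalph}\label{main}
The functor
\[\Mod_{\TMF}\longrightarrow \Sp_\gl,\qquad M\longmapsto \gTMF\otimes_{\TMF}M\]
is fully faithful, and its essential image consists of the elliptic global spectra. Its left adjoint is a symmetric monoidal finite localisation. In particular, $\gTMF$ is the localisation of the global sphere spectrum at the elliptic global spectra.
\end{theoremalph}

No primes are inverted, and no structure is assumed on $X$ beyond that of a global spectrum. For instance, (RR) and (Ab) force $X$ to be $576$-periodic. Perfect $\TMF$-modules form the idempotent completion of a Verdier quotient of compact global spectra. One may also read Theorem~\ref{main} as a definition of the $\E_\infty$-ring $\TMF$ in which no algebraic geometry appears. Our proof that this agrees with the usual definition uses Lurie's moduli interpretation \cite{ec2}.

The idea of recovering an elliptic curve from an equivariant theory goes back to Ginzburg--Kapranov--Vasserot \cite{gkv}, Greenlees \cite{greenlees}, and Lurie \cite{survey}. The closest earlier work is that of Linskens--Meier--Neugebauer \cite{lmn}. They embed global $\E_\infty$-rings into a category of generalised oriented group objects, and use this to compute the $\E_\infty$-endomorphisms of global $K$-theory. Their results take a global $\E_\infty$-ring as input. In Theorem~\ref{main} the multiplication is part of the conclusion, as are the algebraicity and smoothness of the curve. For a description of equivariant $K$-theory as a global localisation, see Schwede \cite{schwedek}.

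\subsection*{Application to operations and multiplications}

Full faithfulness computes all stable operations, whether or not they are multiplicative.

\begin{theoremalph}\label{operations}
\begin{enumerate}
\item For elliptic $X$, evaluation at the unit identifies $\map(\gTMF,X)$ with the underlying spectrum of $X$. In particular,
\[\map_{\Sp_\gl}(\gTMF,\gTMF)\simeq\TMF.\]
\item For $1\leq n\leq\infty$, the category of elliptic $\E_n$-algebras in $\Sp_\gl$ is equivalent to the category of $\E_n$-$\TMF$-algebras. Thus $\gTMF$ is the initial elliptic $\E_n$-algebra, and the space of $\E_n$-structures on $\gTMF$ extending its unit is contractible.
\item Right induction from abelian groups gives a fully faithful embedding of $\Mod_\TMF$ into global spectra for all compact Lie groups.
\end{enumerate}
\end{theoremalph}

This is also a comparison theorem for any future model of equivariant elliptic cohomology. A global ring spectrum satisfying (RR) and (Ab) receives a unique ring map from $\gTMF$. This map is an equivalence as soon as it is one on underlying spectra.

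\subsection*{Riemann--Roch alone}

Condition (RR) amounts to inverting one map of compact global spectra, compatibly with tensor products. Let $\W$ be the resulting localisation of the global sphere, and $W$ its underlying $\E_\infty$-ring.

\begin{theoremalph}\label{chromatic}
Fix a prime and a height $2\leq n<\infty$. If $X$ satisfies \textup{(RR)}, then $T(n)\otimes X$ is elliptic. The map $W\to\TMF$ is a $T(n)$-equivalence. In particular,
\[L_{K(2)}W\simeq L_{K(2)}\TMF,\]
and for $n\geq3$ all fixed points of $X$ are $T(n)$-acyclic.
\end{theoremalph}

We do not determine $W$ itself. We will see that $\pi_0(W\otimes\MUP)$ carries a Weierstrass cubic, so it is natural to ask how $W$ is related to connective $\mathrm{tmf}$.

\subsection*{Outline}

In \S\ref{s:elliptic}, we collect formal properties of the two conditions. In \S\ref{s:abel}, we extract from (Ab) a single perfect $W$-module. Killing it defines a finite localisation $\C$ of $\Sp_\gl$ containing all elliptic global spectra. In \S\ref{s:weierstrass}, we attach a Weierstrass cubic to each complex periodic global ring satisfying (RR), and show that it is smooth for rings in $\C$. In \S\ref{s:modules}, we identify torus-equivariant modules with sheaves on powers of this curve. In \S\ref{s:recover}, we orient the curve and show that it determines the global ring. In \S\ref{s:proof}, we descend from complex bordism and prove Theorems~\ref{main} and~\ref{operations}. In \S\ref{s:chromatic}, we prove Theorem~\ref{chromatic}.

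\subsection*{Notation}

Categories are $\infty$-categories, spectral schemes may be nonconnective, and groups of equivariance are abelian compact Lie groups.
\begin{itemize}
\item $\Glo$ is the global orbit category on the objects $\B A$, and $\Orb_A$ is the orbit category of $A$. The trivial group is $1$, and $A^*$ is the character group of $A$.
\item Following \cite[Th.11.10]{lnp}, a global spectrum is a coherent family of objects $X_A\in\Sp^A$ and maps $\alpha^*X_A\to X_{A'}$, for $\alpha\colon\B A'\to\B A$, which are equivalences for injective $\alpha$. Its underlying spectrum is $X^1$.
\item A \emph{global ring} is a commutative algebra $\R$ in $\Sp_\gl$. We write $R=\R^1$ and $R_*=\pi_*R$. Ordinary spectra act on global spectra with trivial group actions. This applies in particular to the periodic complex bordism Thom $\E_\infty$-ring $\MUP$.
\item Characters are written multiplicatively, so $n\chi$ is a direct sum and $\chi^n$ a tensor power. The Euler class is $a_\chi\colon S^0\to S^\chi$. The projections of $A\times\T$ are $p$ and $z$, so that $p_*$ takes $\T$-fixed points.
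\end{itemize}

\section{Elliptic global spectra}\label{s:elliptic}

We use three standard properties of $\Sp_\gl$; see \cite[\S\S4.4--4.5]{schwede} and \cite{lnp}. First, colimits and tensor products are computed one group at a time. Second, $X\mapsto X_A$ has a left adjoint $Z\mapsto Z/\!\!/A$, which therefore preserves compact objects. Third, the objects $\Sigma^\infty_+\B A$ corepresenting $X\mapsto X^A$ are compact generators, and
\[\Sigma^\infty_+\B A\otimes\Sigma^\infty_+\B A'\simeq\Sigma^\infty_+\B(A\times A').\]
Let $\sh_AX$ be the internal mapping object from $\Sigma^\infty_+\B A$ to $X$. The natural map $(\sh_AX)_G\to(X_{A\times G})^A$ is an equivalence of $G$-spectra, as one sees on fixed points from the third property.

\begin{lemma}\label{reformulation}
Condition \textup{(RR)} holds if and only if, for all $A$, the map
\[X_A\longrightarrow p_*(X_{A\times\T}\otimes S^z)\]
given by inflation and $a_z$ is an equivalence. Condition \textup{(Ab)} holds if and only if
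\[p_*(X_{A\times\T}\otimes S^{V\otimes z})[a_{\det V}^{-1}]=0\]
for all $A$ and all $V$ of dimension zero. In these forms it suffices to consider tori $A$. Each condition is preserved by colimits, desuspensions, and the functors $\sh_{A'}$.
\end{lemma}

\begin{proof}
The functor $p_*$ commutes with restriction to subgroups of $A$. The first claim then follows from the cofibre sequence $\T_+\to S^0\to S^z$, whose first map induces the transfer. For the second, $\Phi^H(Y[a_\chi^{-1}])$ is $\Phi^HY$ if $\chi|_H$ is nontrivial, and zero otherwise. Tori suffice because every group embeds in a torus, and characters extend. The last claim follows as fixed point functors preserve colimits and satisfy the projection formula.
\end{proof}

\begin{recall}\label{finiteloc}
Let $\mathcal K$ be a compactly generated, stable, presentably symmetric monoidal category whose compact objects contain the unit and are closed under tensor products. Let $K$ be compact. The objects $X$ with $\underline{\map}(K,X)=0$ form a reflective subcategory closed under colimits. The reflection is symmetric monoidal and preserves compact objects, and the subcategory satisfies the same hypotheses as $\mathcal K$. Its algebras are the algebras in $\mathcal K$ whose underlying object is local. Every local object is a module over the localised unit.
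\end{recall}

The natural map $X^1\to(X_\T\otimes S^z)^\T$ is corepresented by a map $S^{-z}/\!\!/\T\to\Sph$ of compact global spectra. Take $K$ to be its cofibre. By the formula for $\sh_A$, the local objects are exactly those satisfying (RR). The localised unit is the global ring $\W$ of the introduction.

\begin{recall}\label{tmfrecall}
Let $\mathsf E$ be the universal oriented elliptic curve and put $\mathsf E_T=\Hom(T^*,\mathsf E)$ for a torus $T$. We use the following description of the global ring $\gTMF$ from \cite{gm,glp}; see also \cite[Th.A \& \S7.1]{lmn}. There are colimit preserving symmetric monoidal functors
\[\mathcal F_T\colon\Sp^T\to\QCoh(\mathsf E_T),\]
natural in $T$, and $\mathcal F_\T$ sends $a_z$ to $\O\to\O(e)$. The ring $\gTMF_T$ is the image of $\O$ under the right adjoint of $\mathcal F_T$, with structure maps given by pulling back sections. Thus
\[(\gTMF_T\otimes Z)^T\simeq\Ga(\mathsf E_T,\mathcal F_TZ).\]
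This holds for all $Z$, since global sections preserve colimits by \cite[Th.7.2]{mm}. The map to the Borel theory is restriction to the formal group along the orientation.
\end{recall}

\begin{prop}\label{tmfelliptic}
The global spectrum $\gTMF$ is elliptic.
\end{prop}

\begin{proof}
Let $\pr\colon\mathsf E_T\times\mathsf E\to\mathsf E_T$ be the projection. By Lemma~\ref{reformulation}, it suffices to show that $\O\to\pr_*\O(e)$ is an equivalence, and that $\pr_*\mathcal F_{T\times\T}(S^{V\otimes z})$ vanishes where $\det V\colon\mathsf E_T\to\mathsf E$ is nonzero. We may work over an affine base $\Spec R$. A line bundle $\mathcal L$ has homotopy sheaves $\pi_0\mathcal L\otimes_{\pi_0R}R_*$. By cohomology and base change, both claims can therefore be checked on classical geometric fibres.

The first is then Riemann--Roch. For the second, write $V=\sum\pm\chi_i$. Over a point $g$, the line bundle is $\O(\sum\pm[-\chi_i(g)])$. It has degree zero, and by Abel's theorem it is nontrivial if $(\det V)(g)\neq e$. In that case it has no cohomology.
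\end{proof}

We will use the nilpotence theorem \cite{dhs} in the following form: a ring spectrum whose tensor product with $\MUP$ vanishes is zero. Applied to endomorphism rings, it shows that $\MUP\otimes-$ detects the vanishing of compact objects in any presentable stable category. It also detects generation.

\begin{lemma}\label{nilpotence}
Let $G$ be a compact object of a compactly generated stable category. Suppose that $\map(G,X)=0$ implies $\MUP\otimes X=0$. Then $G$ is a generator.
\end{lemma}

\begin{proof}
The right orthogonal of $G$ is closed under colimits and compactly generated. Its compact objects are killed by $\MUP\otimes-$, so they vanish.
\end{proof}

\section{A compact form of the Abel condition}\label{s:abel}

Fix a global ring $\R$ satisfying (RR). Let $\D_A=\Mod_{\R_A}(\Sp^A)$. We write $\O$ for its unit, $\O(V)=\O\otimes S^V$, and $\Ga$ for $A$-fixed points. A homomorphism $\alpha$ induces an $R$-linear symmetric monoidal functor $\alpha^*$ between these categories. Its right adjoint $\alpha_*$ preserves colimits and satisfies the projection formula, because the compact generators are dualisable. If $\chi$ is a surjective character and $i$ is the inclusion of its kernel, there are fibre sequences
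\begin{equation}\label{euler}
\O(V-\chi)\xrightarrow{a_\chi}\O(V)\longrightarrow i_*i^*\O(V).
\end{equation}
On $\T$ we abbreviate $\O(nz)$ to $\O(n)$ and $a_z$ to $a$, and write $e\colon1\to\T$ for the inclusion. On $\T^2$ we call the two projections $u$ and $z$, and put $d=zu^{-1}$. The kernel of $d$ is the diagonal $\delta\colon\T\to\T^2$.

\begin{mydef}
Let $\PP\subseteq\D_\T$ be the localising subcategory generated by all $\O(n)$. For $n\geq1$, put
\[Q_n=u_*\O(nz-nd)\in\D_\T,\qquad D_\R=\Ga\big((Q_2\otimes Q_3)[a^{-1}]\big)\in\Mod_R.\]
\end{mydef}

The category $\PP$ is closed under tensor products. By \eqref{euler}, it is generated by $e_*\O$ together with any one $\O(n)$. On an elliptic curve, $Q_n$ is supported on the $n$-torsion. So one should read $D_\R=0$ as saying that no point other than the origin is killed by both $2$ and $3$.

\begin{lemma}\label{kunneth}
Let $X$ be an $\R$-module satisfying \textup{(RR)}.
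\begin{enumerate}
\item For $M\in\PP$, the natural map $X_A\otimes_R\Ga M\to p_*(X_{A\times\T}\otimes z^*M)$ is an equivalence. If $M$ is compact, then $\Ga M$ is a perfect $R$-module.
\item The object $Q_n$ is a compact object of $\PP$, and the natural map
\[X_\T\otimes Q_n\to u_*(X_{\T^2}\otimes\O(nz-nd))\]
is an equivalence.
\end{enumerate}
\end{lemma}

\begin{proof}
If $s$ is a section of $p$, then $p_*(X_{A\times\T}\otimes s_*N)\simeq X_A\otimes N$ by the projection formula. This proves (1) for $M=e_*\O$, and (RR) proves it for $M=\O(1)$. These two objects generate $\PP$, and both have fixed points $R$.

For (2), apply \eqref{euler} first to $z$ and then to $d$. This builds $\O(nz-nd)$ in finitely many steps from $\O(z)$ and shifts of objects $s_*\O(m)$, with $s$ a section of $u$. Both claims hold for these pieces.
\end{proof}

In particular, $\Ga(p^*N\otimes z^*M)\simeq\Ga N\otimes_R\Ga M$ for $N\in\D_A$ and $M\in\PP$. We call this the K\"unneth formula.

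\begin{prop}\label{abelmodule}
\begin{enumerate}
\item The $R$-module $D_\R$ is perfect.
\item If $\R\to\R'$ is a map of global rings satisfying \textup{(RR)}, then $D_{\R'}\simeq R'\otimes_RD_\R$.
\item If $X$ is an elliptic $\R$-module, then $X\otimes_RD_\R=0$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) The restriction of $\O(z-d)$ to the kernel of $u$ is the unit. The residual circle acts on it through a map $\T\to\mathrm{GL}_1(\R^\T)$, with homotopy class $j\in\pi_1\R^\T$. Hence the underlying spectrum of $Q_n$ is $\R^\T$, and the circle acts through the class $nj$. The map $\O\otimes\T_+\to Q_n$ adjoint to $b\in\pi_0\R^\T$ therefore has underlying map
\[(b,njb)\colon R\oplus\Sigma R\to\R^\T.\]

Apply $u_*$ to $\O(z-d)\to\O(z)\to\delta_*\O(1)$. By (RR), this identifies $Q_1$ with the fibre of $a\colon\O\to\O(1)$, which is $\O\otimes\T_+$. So $(b,jb)$ is an $R$-basis of $\R^\T$ for some $b$. This $b$ divides $1$, hence $(1,j)$ is a basis too.

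Let $\overline Q_n$ be the cofibre of the map $\O\otimes\T_+\to Q_n$ adjoint to $1$. It is compact in $\PP$, it agrees with $Q_n$ after inverting $a$, and its underlying module is $\Sigma R/n$. The underlying module of $\overline Q_2\otimes\overline Q_3$ thus vanishes, so $a$ acts invertibly on it. Consequently
\[(Q_2\otimes Q_3)[a^{-1}]\simeq\overline Q_2\otimes\overline Q_3\]
is compact in $\PP$, and Lemma~\ref{kunneth}(1) applies.

(2) For any $\R$-module $X$ satisfying (RR), Lemma~\ref{kunneth}(1) gives
\begin{equation}\label{Dformula}
X^1\otimes_RD_\R\simeq\Ga\big((X_\T\otimes Q_2\otimes Q_3)[a^{-1}]\big).
\end{equation}
Take $X=\R'$ and use Lemma~\ref{kunneth}(2).

(3) We have $nz-nd=V\otimes z$ with $V=n(1-u^{-1})$ and $\det V=u^n$. By (Ab) and Lemma~\ref{kunneth}(2), $X_\T\otimes Q_n$ vanishes after inverting $a_{u^n}$. On each nontrivial subgroup $H\subseteq\T$, one of $u^2$ and $u^3$ is nontrivial. So $\Phi^H(X_\T\otimes Q_2\otimes Q_3)=0$ for all such $H$, and \eqref{Dformula} vanishes. Applying this to $\sh_AX$ shows that $X^A\otimes_RD_\R=0$ for all $A$.
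\end{proof}

\begin{mydef}\label{defC}
Let $\C\subseteq\Sp_\gl$ consist of those $X$ which satisfy (RR) and $X\otimes_WD_\W=0$.
\end{mydef}

This is a second instance of Recollection~\ref{finiteloc}, with $K=\W\otimes_WD_\W^\vee$. So $\C$ is a symmetric monoidal finite localisation of $\Sp_\gl$. We write $\LL$ for its unit and $L$ for the underlying ring. By Proposition~\ref{abelmodule}, $\C$ contains every elliptic global spectrum. In particular, there is a unique map of global rings $\LL\to\gTMF$.

\section{The Weierstrass curve of a global ring}\label{s:weierstrass}

In \S\S\ref{s:weierstrass}--\ref{s:recover}, $\R$ satisfies (RR) and $R$ is an $\E_\infty$-$\MUP$-algebra. We put $k=\pi_0R$. We do not assume that $R$ is even or Noetherian. Let $t\in\pi_0R^{B\T}$ be the Euler class of $z$ given by the orientation, and let $F$ be the formal group law.

Inflation identifies the Borel completion of $\R_A$ with $R$, carrying the trivial action. We therefore have multiplicative \emph{expansion} maps
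\[\pi_*\Ga\O(n)\longrightarrow\pi_*(R\otimes S^{nz})^{h\T}=t^{-n}R_*[[t]]\subseteq R_*((t)),\]
under which multiplication by $a$ becomes the inclusion. The next argument uses the same cell filtration as the study of topological Jacobi forms in \cite{bm}.

\begin{prop}\label{free}
For $n\geq1$, the expansion map is injective. Its image is a free $R_*$-module on degree zero classes $1,x_2,\dots,x_n$, where $x_i$ has leading term $t^{-i}$.
\end{prop}

\begin{proof}
The case $n=1$ is (RR). For $n\geq2$, map the fibre sequence
\[\Ga\O(n-1)\to\Ga\O(n)\to\Sigma^{2n}R\]
to its Borel version. By induction, the first arrow is injective on homotopy groups, so we get a short exact sequence. Its surjection takes the coefficient of $t^{-n}$. Both claims follow.
\end{proof}

\begin{construction}\label{curve}
Put $S_0=k$ and $S_n=\pi_0\Ga\O(n)$ for $n\geq1$. Choose $x=x_2$ and $y=x_3$. The monomials $x^iy^j$ with $j\leq1$ and $2i+3j\leq n$ form a basis of $S_n$, and $y^2-x^3\in S_5$. Hence
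\[C=\operatorname{Proj}\bigoplus_{n\geq0}S_n\]
is a Weierstrass cubic over $k$. Writing $e$ for its point at infinity, we have $S_n=H^0(C,\O(ne))$, and $\Lambda=\bigcup S_n\subseteq k((t))$ is the ring of functions on $C\setminus e$.

The homogeneous elements $a\in S_1$ and $xy\in S_5$ define an affine cover of $C$, by $U_1=C\setminus e$ and a neighbourhood $U_2$ of $e$. They also define idempotent algebras $\O[a^{-1}]$ and $\O[(xy)^{-1}]$ in $\PP$. As $e^*(xy)$ is invertible, the cofibres of $a$ and $xy$ have zero tensor product. So $\PP$ is the fibre product of the categories of modules over these two algebras, taken over modules over $\O[(axy)^{-1}]$.

On each of these three pieces $\O(1)$ is trivialised, by $a$ or by $y/x$. The unit is therefore a compact generator, and the piece is the category of modules over its fixed points. By Proposition~\ref{free}, these fixed points are flat $R$-algebras whose $\pi_0$ are the coordinate rings of $U_1$, $U_2$, and $U_1\cap U_2$. They glue to a flat spectral $R$-scheme $E$ with underlying scheme $C$, and we obtain an $R$-linear symmetric monoidal equivalence
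\[\QCoh(E)\simeq\PP.\]
The functor $e^*$ is pullback along a section of $E$ lifting $e$.
\end{construction}

So far $C$ may be singular. The group $\T^2$ provides an action of the formal group on it.

\begin{lemma}\label{translation}
For $f\in\Lambda$, write $f(F(t,s))=\sum_{i\geq0}\sigma_i(f)s^i$ in $k((t))[[s]]$. Then each $\sigma_i(f)$ lies in $\Lambda$. The restriction of $Q_n$ to $U_1$ is the fibre of a map between free modules of rank $n$ with matrix $(\sigma_i(f))$, where $0\leq i<n$ and $f$ runs through a basis of $S_n$.
\end{lemma}

\begin{proof}
Let $\mathcal A_n\in\CAlg(\D_{\T^2})$ be obtained by inverting $a_u$ in the algebra of functions on the unit sphere $S(nd)$. As a module, it is the cofibre of $\O(-nd)\to\O$ with $a_u$ inverted. The K\"unneth formula in the coordinates $(u,d)$ gives
\[\Ga\mathcal A_n\simeq\Ga\O[a^{-1}]\otimes_RR^{\mathbf{CP}^{n-1}},\qquad\pi_0\Ga\mathcal A_n=\Lambda[s]/s^n.\]
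The module $\mathcal A_n$ is built from objects pushed forward from the diagonal, where $z=u$. Hence $a_z$ acts invertibly on it, and $z^*$ induces a ring map $\Lambda\to\Lambda[s]/s^n$.

To compute this map, pass to homotopy fixed points before inverting $a_u$. This embeds $\Lambda[s]/s^n$ in $k((t))[s]/s^n$, where $t$ and $s$ are the Euler classes of $u$ and $d$. The Euler class of $z=ud$ is $F(t,s)$, so the map is $f\mapsto f(F(t,s))$. This proves the first claim.

The object $Q_n[a^{-1}]$ is the fibre of
\[(u_*\O(nz))[a^{-1}]\to u_*(\O(nz)\otimes\mathcal A_n)\simeq u_*\mathcal A_n.\]
The source is free on a basis of $S_n$ by Lemma~\ref{kunneth}, and the map is the one just computed.
\end{proof}

\begin{lemma}\label{singularfixed}
Let $k\to K$ be a map to an algebraically closed field such that $C_K$ is singular, and let $\mathfrak m\subseteq\Lambda_K$ be the ideal of its singular point. Then $\sigma_i(\Lambda_K)\subseteq\mathfrak m$ for all $i>0$.
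\end{lemma}

\begin{proof}
The singular point is unique and differs from $e$. So $\mathfrak m$ is the radical of the Jacobian ideal $\mathfrak j$, the first Fitting ideal of $\Omega^1_{\Lambda_K/K}$. The ring map $\sigma=\sum\sigma_is^i$ extends to an automorphism of $\Lambda_K[s]/s^n$ over $K[s]/s^n$. Fitting ideals are compatible with base change and automorphisms, so $\sigma_i(\mathfrak j)\subseteq\mathfrak j$ for all $i$. The composite
\[\Lambda_K\xrightarrow{\sigma}\Lambda_K[[s]]\to(\Lambda_K/\mathfrak m)[[s]]=K[[s]]\]
thus kills $\mathfrak j$. It kills $\mathfrak m$ as well, since $K[[s]]$ is reduced. Now use $\Lambda_K=K\oplus\mathfrak m$.
\end{proof}

\begin{prop}\label{smooth}
If $D_\R=0$, then $C$ is smooth over $k$.
\end{prop}

\begin{proof}
For $n=2,3$, the matrices of Lemma~\ref{translation} have determinants
\[w_2=\sigma_1(x),\qquad w_3=\sigma_1(x)\sigma_2(y)-\sigma_2(x)\sigma_1(y).\]
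These are the classical Wronskian expressions for division polynomials. If $f$ has leading term $t^{-m}$, then $\sigma_i(f)$ is $\binom{-m}{i}t^{-m-i}$ plus terms of higher order. Hence
\[w_2=-2t^{-3}+\cdots,\qquad w_3=-3t^{-8}+\cdots.\]

For a $\Lambda$-module $N$, an $n\times n$ matrix over $\Lambda$ acts invertibly on $N^n$ if and only if its determinant acts invertibly on $N$. Indeed, the entries of an inverse lie in the centre of $\operatorname{End}_\Lambda(N)$. Applying this twice, $D_\R=0$ implies that the iterated cofibre of $w_2$ and $w_3$ on $\Ga\O[a^{-1}]$ vanishes.

After inverting $2$, the element $w_2$ is a unit Laurent series. It therefore acts injectively on $\Lambda\otimes_kR_*[\tfrac12]\subseteq R_*[\tfrac12]((t))$. So $\pi_0$ of its cofibre is $\Lambda[\tfrac12]/w_2$, on which $w_3$ must act invertibly. After inverting $3$, the same argument applies with the roles exchanged. We conclude that $(w_2,w_3)=\Lambda$. By Lemma~\ref{singularfixed}, both elements vanish at any singular point of a geometric fibre, so there is no such point.
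\end{proof}

\section{Comparison of module categories}\label{s:modules}

Assume in this section and the next that $C$ is smooth, hence an elliptic curve. Exterior products define symmetric monoidal functors
\[\Pi^*\colon\QCoh(E^n)\simeq\PP^{\otimes_Rn}\longrightarrow\D_{\T^n},\]
with right adjoints $\Pi_*$. They preserve colimits and compact objects. By the K\"unneth formula they are fully faithful on the compact generators $\O(i_1)\boxtimes\cdots\boxtimes\O(i_n)$, and hence fully faithful. By construction, they commute with pullback along projections, diagonals, and $e$.

The main step is to show that they see the character $d$. Let $\Delta\colon E\to E^2$ be the diagonal and $\J$ the fibre of $\O\to\Delta_*\O$. Since $C$ is smooth, $\J$ is a line bundle.

\begin{prop}\label{diagonal}
There is an equivalence $\O(d)\simeq\Pi^*\J^{-1}$ under $\O$.
\end{prop}

\begin{proof}
We have $\Pi_*\O=\O$ and $\Pi_*\delta_*\O=\Delta_*\O$. By \eqref{euler}, it follows that $\Pi_*\O(-d)=\J$. The dual of the counit $\Pi^*\J\to\O(-d)$ is a map
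\[\varepsilon\colon\O(d)\to\Pi^*\J^{-1}\]
under $\O$. Let $N$ be the cofibre of $\Pi_*\varepsilon\colon\Pi_*\O(d)\to\J^{-1}$.

The cofibre of $\O\to\Pi_*\O(d)$ is $\Sigma^2\Delta_*\O$. So the source and target of $\Pi_*\varepsilon$ both agree with $\O$ away from the diagonal, and $N$ vanishes there. Next consider
\[\O_E\longrightarrow\pr_{1*}\Pi_*\O(d)=\Pi_*u_*\O(d)\longrightarrow\pr_{1*}\J^{-1}.\]
The first map is an equivalence by (RR) in the coordinates $(u,d)$. The composite is an equivalence by the classical Riemann--Roch theorem on $C$. Hence $\pr_{1*}N=0$. For each affine open $U\subseteq E$, excision now gives
\[\Ga(U\times U,N)\simeq\Ga(U\times E,N)=0.\]
These affine opens cover the diagonal, so $N=0$.

Thus $\Pi_*\varepsilon$ is an equivalence, and the counit $\Pi^*\Pi_*\O(d)\to\O(d)$ provides a section of $\varepsilon$. A split epimorphism between invertible objects is an equivalence.
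\end{proof}

For a group $A$, put $C_A=\Hom(A^*,C)$. A homomorphism $\alpha\colon A'\to A$ induces a morphism $\alpha_C\colon C_{A'}\to C_A$.

\begin{theorem}\label{modules}
The functors $\Pi^*\colon\QCoh(E^n)\to\D_{\T^n}$ are equivalences. For each homomorphism $\alpha\colon\T^n\to\T^m$, the functor $\alpha^*$ is equivalent to pullback along a morphism $E^n\to E^m$ over $R$ which lifts $\alpha_C$.
\end{theorem}

For $\gTMF$ itself such an equivalence is known; see the discussion following \cite[Th.C]{lmn}.

\begin{proof}
Consider the characters $\chi$ of $\T^n$ for which $\chi^*\PP$ lies in the image of $\Pi^*$. They include the coordinates. If they include $\chi_1$ and $\chi_2$, then they include $\chi_2\chi_1^{-1}$: pull back Proposition~\ref{diagonal} along $(\chi_1,\chi_2)$. So all characters have this property. Every orbit of $\T^n$ is a product of circles $S(\chi)$, and $\O\otimes S(\chi)_+$ lies in $\chi^*\PP$. Orbits generate $\D_{\T^n}$, so $\Pi^*$ is essentially surjective.

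The homomorphisms satisfying the second claim include $e$ and the projections. They are closed under composition, and under pairing $(\alpha,\beta)$ because $\QCoh(E^m)\simeq\QCoh(E)^{\otimes_Rm}$. It therefore remains to treat $d$.

By Proposition~\ref{diagonal}, $d^*\O(1)$ is the line bundle $\J^{-1}$ and $d^*a$ is its canonical section. The section $d^*(xy)$ is invertible along the diagonal, because $d\delta$ factors through $e$. So the nonvanishing loci $V_1$ and $V_2$ of $d^*a$ and $d^*(xy)$ cover $E^2$. Applying $d^*$ to the localisations in Construction~\ref{curve} gives ring maps
\[\Ga(U_i,\O_E)\to\Ga(V_i,\O_{E^2}),\]
compatible on the overlap. These define a morphism $E^2\to E$ whose pullback functor is $d^*$.

Its underlying morphism $C^2\to C$ sends the diagonal to $e$. It restricts to the identity on $e\times C$, since $d$ restricts to the identity on $1\times\T$. A morphism of abelian schemes preserving the origin is a homomorphism \cite[Cor.6.4]{git}. So it is $(P,P')\mapsto P'-P$, which is $d_C$.
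\end{proof}

\begin{cor}\label{converse}
If $C$ is smooth, then $\R$ is elliptic and $D_\R=0$.
\end{cor}

\begin{proof}
By Theorem~\ref{modules}, $\O(V\otimes z)$ is a line bundle with the same classical fibres as in the proof of Proposition~\ref{tmfelliptic}. That proof gives (Ab). Now apply Proposition~\ref{abelmodule}(3).
\end{proof}

\section{Recovering a global ring from its curve}\label{s:recover}

We now make Theorem~\ref{modules} coherent and extend it to disconnected groups.

\begin{construction}\label{opens}
For a torus $T$ and a quasi-compact open $U\subseteq C_T$, let $\O_U\in\D_T$ correspond to the pushforward of the structure sheaf of $U$. This is an idempotent algebra. Theorem~\ref{modules} gives $\alpha^*\O_U\simeq\O_{\alpha_C^{-1}U}$, so it does not depend on the coordinates chosen on $T$.

For a general group, choose an embedding $i\colon A\to T$, with quotient $q\colon T\to T/A$. Then $i_*\O$ is the pullback along $q$ of the structure sheaf of the zero section. As $q_C$ is flat with kernel $C_A$, we find
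\begin{equation}\label{torsionflat}
\pi_*(i_*\O)\cong\O_{C_A}\otimes_kR_*
\end{equation}
as sheaves on $C_T$. Moreover, $i^*M=0$ if and only if $M\otimes i_*\O=0$. It follows that $i^*\O_{U'}$ depends only on $U=U'\cap C_A$, and we call it $\O_U\in\D_A$. Every homomorphism between subgroups of tori extends to the ambient tori. Hence $\O_U$ is independent of $i$, and $\alpha^*\O_U\simeq\O_{\alpha_C^{-1}U}$ for all homomorphisms $\alpha$. These algebras satisfy descent for finite open covers, since they do so for tori.

Let $\I$ be the category of pairs $(A,U)$, with $U\subseteq C_A$ a quasi-compact open. A morphism $(A',U')\to(A,U)$ is a map $\alpha\colon\B A'\to\B A$ in $\Glo$ with $\alpha_C(U')\subseteq U$. Idempotent algebras form a poset, so no further choices are needed to assemble the $\O_U$ into a section
\[\widetilde\R\colon(A,U)\longmapsto\O_U\in\CAlg(\Sp^A)\]
of the coCartesian fibration over $\I^\op$ with these fibres. Its restriction to the pairs $(A,C_A)$ is $\R$.

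Taking fixed points gives a functor $\Ga\widetilde\R\colon\I^\op\to\CAlg$. By \eqref{torsionflat}, it equips each $C_A$ with the structure of a flat spectral $R$-scheme $E_A$. We obtain a functor $E_\bullet$ from $\Glo$ to spectral $R$-schemes, with $E_\T=E$.
\end{construction}

We also record the geometric fixed points. Every proper subgroup of $H$ lies in the kernel of a nontrivial character. So, as in tom Dieck's localisation formula, $\Phi^H$ is computed by inverting all $a_\chi$ with $1\neq\chi\in H^*$ and taking $H$-fixed points. For $H\subseteq A$ and affine $U\subseteq C_A$, this gives
\begin{equation}\label{geometric}
\Phi^H\O_U\simeq\colim_{U'}\Ga(U',\O_{E_H}).
\end{equation}
Here $U'$ runs through the affine opens obtained from $U\cap C_H$ by removing the kernels of finitely many $\chi_C$ with $\chi\neq1$.

\begin{prop}\label{oriented}
The restriction of $E_\bullet$ to tori makes $E$ an oriented elliptic curve $E(\R)$ over $R$, and $E(\R)$ determines $E_\bullet$. The orientation is given on functions by expansion in $t$. A map $\R\to\R'$ of global $\MUP$-algebras satisfying \textup{(RR)} induces an equivalence $E(\R')\simeq E(\R)\times_{\Spec R}\Spec R'$.
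\end{prop}

\begin{proof}
By \cite[\S3]{gm}, the assignment
\[\B A\mapsto\widehat{\B A}=\Map(\B A,\B\T)\simeq\Z[2]\oplus A^*\]
is a fully faithful contravariant functor from $\Glo$ to connective $\Z$-modules under $\Z[2]$. It identifies tori with the finitely generated free objects. A product preserving functor on tori is therefore the same as a preoriented abelian group object $E$, and its right Kan extension to $\Glo$ is $\B A\mapsto\Hom(\widehat{\B A},E)$.

Our functor preserves products of tori by Theorem~\ref{modules}. Since $E$ is flat with underlying scheme $C$, we obtain a preoriented elliptic curve. Here we use that flat schemes over $R$ and over $\tau_{\geq0}R$ are equivalent, by \cite[Pr.7.2.2.24]{ha}. For $A\subseteq T$, the scheme $E_A$ is the fibre of $E_T\to E_{T/A}$, as both are flat over $R$ with underlying scheme $C_A$. The right Kan extension has the same property, so it agrees with $E_\bullet$.

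The preorientation is the map $B\T=\Map(\B1,\B\T)\to E(R)$. On functions near $e$, it is the map from fixed points to homotopy fixed points
\[\Ga\O_{U_2}\to R^{B\T},\]
which is expansion in $t$. The local parameter $x/y$ at $e$ has leading term $t$. Hence the induced map from the Quillen formal group to the formal completion of $E$ is an equivalence. By \cite[Pr.4.3.23]{ec2}, this means that $E$ is oriented.

Finally, $\R\to\R'$ carries $x$ and $y$ to Weierstrass coordinates for $\R'$. The curve of $\R'$ is thus the base change of $C$, compatibly with the algebras $\O_U$. This gives a natural map $E'_\bullet\to E_\bullet\times_{\Spec R}\Spec R'$, which is an equivalence by flatness.
\end{proof}

The next statement can also be deduced from Theorem~\ref{modules} and \cite[Th.C]{lmn}. We give a direct proof.

\begin{prop}\label{rigidity}
Let $\R_1$ and $\R_2$ be global rings as in this section, with the same underlying $\MUP$-algebra $R$. If $E(\R_1)\simeq E(\R_2)$ as oriented elliptic curves over $R$, then there is an equivalence $\R_1\simeq\R_2$ inducing the identity of $R$.
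\end{prop}

\begin{proof}
By Proposition~\ref{oriented}, the two functors $E_\bullet$ are equivalent. So we may identify the two categories $\I$ and the two functors $\Ga\widetilde\R_i\colon\I^\op\to\CAlg$.

\emph{The underlying naive rings agree.} Let $\iota\colon\Fun(\Orb_A^\op,\Sp)\to\Sp^A$ be the symmetric monoidal functor from naive to genuine $A$-spectra. It is natural in $\B A$. Its right adjoints turn $\widetilde\R_i$ into a section $N_i$ of naive rings, with
\[N_i(A,U)(A/H)=\widetilde\R_i(A,U)^H.\]
Let $\I'$ be the full subcategory of the arrow category of $\I$ on the maps $(H,U\cap C_H)\to(A,U)$ given by inclusions of subgroups. Taking images of homomorphisms shows that the target functor $\I'\to\I$ is a coCartesian fibration with fibres $\Orb_A$. A section of naive rings is the same as a functor $\I'^{\,\op}\to\CAlg$; compare \cite[\S6]{lnp}. Each arrow receives a natural map from the identity of its source. Applying $N_i$ to it gives the structure map
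\[N_i(A,U)(A/H)\to N_i(H,U\cap C_H)(H/H),\]
which is an equivalence by Construction~\ref{opens}. So $N_i$ is the composite of $\Ga\widetilde\R_i$ with the source functor. Hence $N_1\simeq N_2$, and we call this section $N$.

\emph{The genuine rings agree on affine pairs.} Use the counits to form the section
\[\mathbf P=\widetilde\R_1\otimes_{\iota N}\widetilde\R_2.\]
Let $U\subseteq C_A$ be affine and $H\subseteq A$. Then $\Phi^H\iota N(A,U)=N(A,U)(A/H)$ is the ring of functions on $U\cap C_H$ in $E_H$. By \eqref{geometric}, the two rings $\Phi^H\widetilde\R_i(A,U)$ are the same idempotent algebra over it. Geometric fixed points are symmetric monoidal and jointly conservative. So both maps $\widetilde\R_i\to\mathbf P$ are equivalences on the full subcategory $\I_{\mathrm{aff}}\subseteq\I$ of pairs with $U$ affine.

\emph{Affine pairs determine the section.} It suffices to show that each $\widetilde\R_i$ is the relative right Kan extension of its restriction to $\I_{\mathrm{aff}}^\op$. This means that
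\[\O_U\longrightarrow\lim_{\alpha\colon(A',U')\to(A,U)}\alpha_*\O_{U'}\]
is an equivalence, where the limit is over affine pairs mapping to $(A,U)$. This is clear for affine $U$. In general, choose a finite affine cover of $U$, with intersections $U_I$. Since $C_A$ is separated, the opens $U_I$ and $U'\cap\alpha_C^{-1}U_I$ are affine. The functor
\[(A',U')\mapsto(A',U'\cap\alpha_C^{-1}U_I)\]
is right adjoint to the inclusion of affine pairs over $(A,U_I)$ into affine pairs over $(A,U)$, and hence cofinal. Descent on each $U'$ therefore rewrites the limit as
\[\lim_I\ \lim_{(A',U')}\alpha_*\O_{U'\cap\alpha_C^{-1}U_I}\simeq\lim_I\O_{U_I}\simeq\O_U.\]

Thus $\widetilde\R_1\simeq\widetilde\R_2$, by an equivalence which is the identity at the affine pair $(1,\Spec k)$. Restrict to the pairs $(A,C_A)$.
\end{proof}

\section{Proving the characterisation}\label{s:proof}

We return to the localisation $\C$ of Definition~\ref{defC} and its unit $\LL$. In this section, put
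\[\R=\LL\otimes\MUP,\qquad\R'=\gTMF\otimes\MUP,\]
and let $\phi\colon\R\to\R'$ be the canonical map. Both rings lie in $\C$. By Propositions~\ref{abelmodule}(2) and~\ref{smooth}, their Weierstrass curves are smooth, so \S\S\ref{s:modules}--\ref{s:recover} apply to them.

\begin{prop}\label{generation}
The functor $\LL\otimes_L-\colon\Mod_L\to\C$ is a symmetric monoidal equivalence. Each $\LL^A$ is a perfect $L$-module.
\end{prop}

\begin{proof}
Suppose that $X\in\C$ has $X^1=0$, and put $Y=X\otimes\MUP$. By (RR), $Y^{\T^m}=0$ for all $m$. By Theorem~\ref{modules}, the category of $\R_{\T^n}$-modules is generated by exterior products of copies of $\O$ and $\O\otimes\T_+$. These corepresent the fixed points for the coordinate subtori. Hence $Y_{\T^n}=0$ for all $n$, and $Y=0$.

By Lemma~\ref{nilpotence}, the compact unit $\LL$ generates $\C$, which proves the first claim. The image of $\Sigma^\infty_+\B A$ in $\C$ is compact, so it corresponds to a perfect $L$-module. Its dual is $\LL^A$.
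\end{proof}

\begin{prop}\label{muequivalence}
The map $\phi\colon\R\to\R'$ is an equivalence.
\end{prop}

\begin{proof}
The ring $R'=\TMF\otimes\MUP$ corepresents the functor sending an $\E_\infty$-$\MUP$-algebra to its space of oriented elliptic curves. It is even periodic, and $\pi_0R'$ classifies elliptic curves with a coordinate on their formal group. This follows from Lurie's moduli interpretation \cite[Pr.7.2.10 \& Th.7.0.1]{ec2} and from \cite[Th.7.2]{mm}, since the base change of the moduli stack to $\MUP$ is affine.

The curve $E(\R')$ is thus classified by an $\MUP$-algebra endomorphism $\theta$ of $R'$. By Recollection~\ref{tmfrecall}, the modules $S_n$ attached to $\R'$ are the sections of $\O(ne)$ on the tautological curve over $\pi_0R'$. Their expansions in $t$ are the expansions in the tautological coordinate. By Proposition~\ref{oriented}, $\pi_0\theta$ therefore classifies the tautological curve and coordinate. So $\theta$ is an equivalence, and $E(\R')$ is itself universal.

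Let $\psi\colon R'\to R$ be the $\MUP$-algebra map with $\psi^*E(\R')\simeq E(\R)$. Since $\phi^*E(\R)\simeq E(\R')$, universality gives $\phi\psi\simeq\mathrm{id}$ on $R'$. On the other hand, Propositions~\ref{oriented} and~\ref{rigidity} give an equivalence $\R'\otimes_{R'}R\simeq\R$ inducing the identity of $R$. So $\psi$ lifts to a map $\R'\to\R$ of global $\MUP$-algebras. But $\R$ is the initial commutative $\MUP$-algebra in $\C$, hence $\psi\phi\simeq\mathrm{id}$. Thus $\phi$ is an equivalence on underlying rings, which suffices by Proposition~\ref{generation}.
\end{proof}

It remains to remove $\MUP$. We do not know in advance that $L$ is $\mathrm{MU}$-local, so this needs a further argument. We use points of finite order to construct complex orientations.

\begin{prop}\label{conservative}
If $M$ is an $L$-module with $M\otimes\MUP=0$, then $M=0$.
\end{prop}

\begin{proof}
Let $\ell\geq5$ be a prime, let $\mu_\ell\subseteq\T$ be the subgroup of order $\ell$, and put
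\[L'=\Phi^{\mu_\ell}\LL[\tfrac1\ell].\]
This commutative $L[\tfrac1\ell]$-algebra is a retract of $\LL^{\mu_\ell}[\tfrac1\ell]$ as a module, so it is perfect. By \eqref{geometric}, $L'\otimes\MUP$ is flat over $R[\tfrac1\ell]$, and its $\pi_0$ is the ring of functions on $C[\ell]\setminus e$. It is therefore locally free of rank $\ell^2-1$. By Lemma~\ref{nilpotence}, $L'$ generates the category of $L[\tfrac1\ell]$-modules.

We claim that $L'$ is complex orientable. Consider the perfect $L'$-modules
\[G_m=L'\otimes_L(\LL_\T\otimes S^{mz})^\T,\qquad m\geq1.\]
Restricting along the two embeddings $z,z^2\colon\mu_\ell\to\T$ and taking geometric fixed points gives maps
\[\mathrm{ev}_m\colon G_m\to L'\oplus L',\]
compatible with multiplication by $a$. After tensoring with $\MUP$, they evaluate functions at $P$ and $2P$, where $P$ is the tautological point of order $\ell$. The determinant of $\mathrm{ev}_2$ then becomes $x(2P)-x(P)$. This is a unit, since $2P\neq\pm P$ in every fibre. The cofibre of $\mathrm{ev}_2$ is perfect and killed by $\MUP$, so $\mathrm{ev}_2$ is an equivalence.

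The first component of $\mathrm{ev}_1$ is also an equivalence, by (RR). It follows that $G_1\to G_2$ and $G_2\to G_3$ are split monomorphisms. So the restriction maps $G_m\to\Sigma^{2m}L'$ are split epimorphisms for $m=2,3$. They factor through $(L'\otimes S^{mz})^{h\T}$. Lifting the generator therefore trivialises $L'\otimes S^{mz}$ as a local system of $L'$-modules on $B\T$. Dividing the trivialisation for $m=3$ by that for $m=2$ gives a Thom class for the tautological line bundle. This proves the claim.

Every $L'$-module is consequently a retract of its tensor product with $\mathrm{MU}$. So $M\otimes_LL'=0$, and $M[\tfrac1\ell]=0$ because $L'$ is a generator. Taking $\ell=5$ and $\ell=7$ gives $M=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Apply Proposition~\ref{conservative} to the cofibre of $L\to\TMF$, which is killed by $\MUP$ by Proposition~\ref{muequivalence}. We find $L\simeq\TMF$. By Proposition~\ref{generation}, $\LL\simeq\gTMF$ and the functor in the theorem is a symmetric monoidal equivalence onto the finite localisation $\C$.

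Every elliptic global spectrum lies in $\C$ by Proposition~\ref{abelmodule}(3). Conversely, every object of $\C$ is built from $\gTMF$ by colimits and desuspensions. It is therefore elliptic by Proposition~\ref{tmfelliptic} and Lemma~\ref{reformulation}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{operations}]
Part (1) is the universal property of the localisation $\Sph\to\gTMF$. Part (2) follows from the description of algebras in Recollection~\ref{finiteloc}, since the unit of a symmetric monoidal category has a unique $\E_n$-structure extending its identity map. Part (3) holds because restriction to a smaller global family has a fully faithful right adjoint \cite[Th.4.5.1]{schwede}.
\end{proof}

\section{An application to chromatic localisations}\label{s:chromatic}

Condition (Ab) was used to exclude singular cubics. These do not occur at finite heights above one. As we have not identified $F$ with the formal group of a singular cubic, we argue directly.

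\begin{lemma}\label{height}
In the situation of Lemma~\ref{singularfixed}, suppose that $K$ has positive characteristic. Then $F_K$ has height $1$ or $\infty$.
\end{lemma}

\begin{proof}
Suppose not. Then all homomorphisms from $F_K$ to $\widehat{\mathbf G}_m$ or $\widehat{\mathbf G}_a$ are trivial. By Lemma~\ref{singularfixed}, the operators $\sigma_i$ preserve each power $\mathfrak m^j$. On the finite-dimensional space $\Lambda_K/\mathfrak m^j$, they define a matrix $\rho(s)=\sum\sigma_is^i$ satisfying
\[\rho(0)=1,\qquad\rho(F(s,s'))=\rho(s)\rho(s').\]
The $\sigma_i$ commute, so we may take $\rho$ to be upper triangular. Its diagonal entries are homomorphisms to $\widehat{\mathbf G}_m$, hence equal to $1$. By induction on the distance from the diagonal, the remaining entries are homomorphisms to $\widehat{\mathbf G}_a$, hence zero.

So for $i>0$, the image of $\sigma_i$ lies in $\bigcap_j\mathfrak m^j$, which is zero as $\Lambda_K$ is a Noetherian domain. The power series $g=1/x=t^2+\cdots$ then satisfies $g(F(t,s))=g(t)$. Setting $t=0$ gives $g=0$, a contradiction.
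\end{proof}

\begin{proof}[Proof of Theorem~\ref{chromatic}]
Call the prime $\ell$. We first show that $D_\W\otimes T(n)=0$. Choose the telescope $T(n)$ to be a ring spectrum. Then $D_\W\otimes T(n)$ is a module over the ring spectrum
\[\operatorname{End}_W(D_\W)\otimes T(n)\simeq D_\W^\vee\otimes_WD_\W\otimes T(n).\]
By the nilpotence theorem, it suffices to show that $D_\R\otimes T(n)=0$ for $\R=\W\otimes\MUP$.

Let $\mathrm{disc}\in k=\pi_0R$ be the discriminant of the Weierstrass cubic of $\R$. By Corollary~\ref{converse} and Proposition~\ref{abelmodule}(2), $D_\R[\mathrm{disc}^{-1}]=0$. So the elements $\mathrm{disc},\ell,v_1,\dots,v_{n-1}$ act locally nilpotently on $\pi_*(D_\R\otimes T(n))$, while $v_n$ acts invertibly. Since $n\geq2$, Lemma~\ref{height} shows that $v_n$ lies in the radical of $(\mathrm{disc},\ell,v_1,\dots,v_{n-1})$. These homotopy groups therefore vanish.

If $X$ satisfies (RR), it follows that $T(n)\otimes X$ lies in $\C$, so it is elliptic by Theorem~\ref{main}. The localisation onto $\C$ commutes with tensoring by spectra. Hence $T(n)\otimes\W\to T(n)\otimes\gTMF$ is an equivalence. A $T(2)$-equivalence is a $K(2)$-equivalence, which gives $L_{K(2)}W\simeq L_{K(2)}\TMF$. For $n\geq3$ we have $T(n)\otimes W\simeq T(n)\otimes\TMF=0$, and each $X^A$ is a $W$-module.
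\end{proof}

\end{document}
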